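\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dv}{div}

\title[Robust transitivity without Anosov flows]{Robust transitivity without Anosov flows in hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct robustly transitive diffeomorphisms on infinitely many closed hyperbolic 3-manifolds which carry no Anosov flow, and hence no partially hyperbolic diffeomorphism. These manifolds are non-orientable. The construction starts from a pseudo-Anosov map and a choice of orientation at each singular orbit. It also gives robustly transitive diffeomorphisms on every circle bundle over a closed orientable hyperbolic surface that satisfies the Milnor--Wood inequality.
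\end{abstract}

\maketitle

\section{Introduction}

A diffeomorphism $f$ of a closed manifold is \emph{transitive} if it has a dense forward orbit. It is \emph{robustly transitive} if every diffeomorphism in a $C^1$-neighborhood of $f$ is transitive. In dimension three, the work of D\'iaz, Pujals and Ures \cite{DPU} (see also \cite[Chapter 7]{BDV}) leaves two possibilities for a robustly transitive $f$. It may be \emph{partially hyperbolic}, meaning that it has a dominated splitting $E^s\oplus E^c\oplus E^u$ into line fields with $E^s$ uniformly contracted and $E^u$ uniformly expanded. Otherwise, up to replacing $f$ by $f^{-1}$, it has a dominated splitting $E^{cs}\oplus E^u$ in which the line field $E^u$ is uniformly expanded and area along $E^{cs}$ is uniformly contracted. We call a diffeomorphism with such a splitting \emph{volume hyperbolic}.

One of the motivations for classifying partially hyperbolic diffeomorphisms is to find out which manifolds support robust dynamics \cite{Bo,Po}. The answer for partial hyperbolicity is given by Anosov flows. Fenley and Potrie proved that a closed hyperbolic 3-manifold with a partially hyperbolic diffeomorphism has an Anosov flow \cite[Theorem A]{FP1}. They later obtained the same conclusion for chain-transitive partially hyperbolic diffeomorphisms whenever the fundamental group has exponential growth \cite{FP2}. It is natural to expect the same answer for robust transitivity itself. We show that this fails, even among hyperbolic manifolds.

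\begin{thmintro}\label{teoA}
There are infinitely many closed hyperbolic 3-manifolds which admit a robustly transitive diffeomorphism, but admit no Anosov flow and no partially hyperbolic diffeomorphism.
\end{thmintro}

\subsection{Statements}

The construction also applies to circle bundles.

\begin{thmintro}\label{teoB}
Let $N$ be an oriented circle bundle with Euler number $e$ over a closed oriented surface of genus $g\ge2$. If $|e|\le 2g-2$, then $N$ admits a robustly transitive diffeomorphism.
\end{thmintro}

For comparison, such a bundle has an Anosov flow only if $e$ is a non-zero divisor of $2g-2$ \cite{Gh}. The same restriction holds for transitive partially hyperbolic diffeomorphisms \cite{HaPS}.

Both results come from one statement. Let $\varphi$ be a pseudo-Anosov homeomorphism of a closed surface $\Sigma$, orientable or not, and let $M_\varphi$ be its mapping torus. A \emph{signing} $\sigma$ is a choice, for each singular orbit of the suspension flow, of an orientation of the transverse discs which is preserved along the orbit. In \S\ref{ss.bundle} we associate to $\sigma$ an oriented circle bundle $E\to M_\varphi$.

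\begin{thmintro}\label{teoC}
Suppose that the unstable foliation of $\varphi$ is not orientable, and let $\sigma$ be a signing.
\begin{enumerate}
\item[(i)] The total space $N$ of the restriction of $E$ to a fiber $\Sigma$ admits a robustly transitive diffeomorphism.
\item[(ii)] If the Euler class $e(E)\in H^2(M_\varphi;\Z)$ has finite order $m$, then a connected cover of $M_\varphi$, of degree dividing $m$, admits a robustly transitive diffeomorphism.
\end{enumerate}
These diffeomorphisms are $C^\infty$ and volume hyperbolic.
\end{thmintro}

\subsection{Idea of proof}

We build a flow on the 4-manifold $E$ which has $N$ as a global cross section. When $e(E)$ is torsion, the flow has a second cross section which covers $M_\varphi$. Robust transitivity passes from one section to the other.

Suppose first that $\Sigma$ is oriented and all signs agree. Then $N$ is the unit tangent bundle. The flow combines the action of $\varphi$ on cooriented curves with their propagation as wave fronts, and the unstable direction is given by convex fronts. Far from the singularities, this direction does not need propagation along the stable foliation of $\varphi$. We can therefore switch that part off, and switch it on again near each singularity with whichever local orientation we like. This changes the Euler class. A strong stable bundle may be lost, but the unstable bundle survives.

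The proof has four steps. We show that the flow is volume hyperbolic, by means of a Riccati equation. We exhibit a heterodimensional cycle between two periodic orbits $P$ and $Q$. We prove that there is no closed unstable curve in the universal cover of $N$. Finally, we combine this with global shadowing to show that $W^s(P)\cup W^s(Q)$ and $W^u(P)\cup W^u(Q)$ are robustly dense. A blender then gives robust transitivity.

\subsection{Context and comments}

All robustly transitive diffeomorphisms in dimension three that we know of in the literature live on manifolds which also carry partially hyperbolic ones. See \cite{BD1,BGHP,CP}, and \cite{NOR} for the related stably ergodic examples.

The manifolds in Theorem \ref{teoA} are non-orientable, and this is used to exclude Anosov flows. Theorem \ref{teoC} applies to many orientable hyperbolic manifolds too (Remark \ref{r.orient}), but we do not prove that any of these lacks an Anosov flow. We also make no claim about volume preserving examples.

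\subsection{Organization of the paper and dependence on previous works}

In \S\ref{s.prelim} we fix notation and in \S\ref{s.model} we study the flow near one singularity. The four steps occupy \S\ref{s.vol}--\S\ref{s.rt}. Theorems \ref{teoA} and \ref{teoB} are deduced in \S\ref{s.final}.

Partially hyperbolic diffeomorphisms of unit tangent bundles in pseudo-Anosov classes are due to Bonatti, Gogolev, Hammerlindl and Potrie \cite{BGHP}. Our flow with all signs equal is a variant of their examples. Its form away from the singularities resembles the example of \cite{HHU}. Reversing orientations at some singular orbits in order to cancel an Euler class is an idea of Calegari and Dunfield \cite{CD}, who used it for actions on the circle. Flows on circle bundles over fibered hyperbolic 3-manifolds appear in the recent work of Fenley, Mann and Potrie \cite{FMP}, and changing the cross section of a flow is classical \cite{Fr}. We also use global shadowing \cite{Han,Fa}, the comparison of length and volume from \cite{BBI}, and the idea of the avalanche principle \cite{GS}. The main results used without proof are those on blenders in \S\ref{ss.blender} and those quoted in \S\ref{s.final}.

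\section{Preliminaries}\label{s.prelim}

\subsection{Flat structures}

Let $\lambda>1$ be the dilatation of $\varphi$ and put $\ell=\log\lambda$. The surface $\Sigma$ has a flat metric with cone angle $p\pi$ at each singularity with $p\geq3$ prongs. The flat charts $(x,y)$ have transitions $(x,y)\mapsto(\pm x+c,\pm y+c')$, and $\varphi$ multiplies $x$ by $\lambda$ and $y$ by $\lambda^{-1}$. Unstable leaves are horizontal.

Write $M=M_\varphi=(\Sigma\times\R)/\big((q,z+\ell)\sim(\varphi q,z)\big)$. On the fiber at height $z$ we multiply the coordinate $x$ by $e^z$ and the coordinate $y$ by $e^{-z}$. In these charts the suspension flow is generated by
$$V=\partial_z+x\,\partial_x-y\,\partial_y .$$
Let $r$ be the distance, within a fiber, to the singular set. Fix a small $r_0$. Charts centered at a singular orbit identify the tube $\{r\le 2r_0\}$ around it with a quotient of (a disc in a flat cone)$\times\R$. If the orbit is signed, the gluing map is a rotation by a multiple of $\pi$ composed with a translation in $z$.

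On the universal cover $\wt\Sigma$, let $d$ be the flat distance, and let $d_x,d_y$ be the pseudo-distances defined by $|dx|$ and $|dy|$. The associated metric spaces $T_x,T_y$ are $\R$-trees. A lift $\wt\varphi$ multiplies $d_x$ by $\lambda$ and $d_y$ by $\lambda^{-1}$. Flat geodesics realize both pseudo-distances. Hence $d\le d_x+d_y$, and $d_y$-balls are convex.

\subsection{Smoothing the cone points}

Take the oriented flat cone of angle $p\pi$. Replace its open unit disc by a rotationally symmetric disc, the \emph{plug}, so as to obtain a smooth complete plane $C_p$ of curvature $-k$. We require $k$ to be positive on the plug and radially non-increasing. To construct $C_p$, solve $G''=kG$ for a multiple of a fixed bump function $k$, chosen so that the final slope of $G$ is $p/2$, and rescale the metric $dr^2+G^2d\vartheta^2$. Outside the plug we keep the flat coordinates and the flat radius $r$. Plugs count as part of $\{r\le1\}$.

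The flat metric extends slightly into the plug. Since $k$ is monotone, the two metrics differ there by $O(k)$ in the $C^2$ norm. The function $xy$ is well defined on the oriented cone. Cut it off radially inside the plug, and let $V_0$ be its Hamiltonian vector field for the smooth area form, with the sign for which $V_0=x\partial_x-y\partial_y$ outside the plug. Then $V_0$ is invariant under rotation by $\pi$, and $A=\nabla V_0$ satisfies
\begin{equation}\label{e.A}
\operatorname{tr}A=0,\qquad \nabla A=O(k),\qquad A=\operatorname{diag}(1,-1)+O(k)
\end{equation}
in a suitable orthonormal frame at each point. Near the boundary of the plug this follows from the comparison of the metrics. In the rest of the plug $k$ is bounded below.

\subsection{The bundle associated to a signing}\label{ss.bundle}

Given a small $\eps>0$, insert a plug scaled by $\eps$ at each singular point of each fiber. We still write $k$ for the function on the unscaled plug, extended by zero to $M$.

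Outside the plugs, $E$ has a fiber coordinate $t\in\R/2\pi\Z$ in each flat chart. A transition reversing $x$ replaces $t$ by $t+\pi$. Reversing $y$ has no effect on $t$. Over the tube around a singular orbit, $E$ is the unit tangent bundle of the smoothed discs. We glue the two parts by identifying $t$ with $\cos t\,\partial_x+\sin t\,\partial_y$ in charts that are positively oriented for $\sigma$. These charts differ by $(x,y)\mapsto(-x,-y)$, so the gluing is consistent. Near singular orbits we only use such charts. The topological type of the oriented bundle $E$ does not depend on $\eps$.

Let $N$ be the part of $E$ over $\{z=0\}$. We write $\Pi:N\to\Sigma$ for the bundle projection followed by a fixed Lipschitz collapse of each plug onto the flat disc it replaced. The lift $\wt N\to\wt\Sigma$ is also denoted by $\Pi$.

\subsection{Blenders}\label{ss.blender}

Invariant manifolds of a periodic orbit always refer to the whole orbit. We use the following known consequence of the theory of Bonatti and D\'iaz \cite{BD1}; compare \cite[\S6.2]{BDV} and \cite[\S2]{CP}.

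\begin{prop}\label{p.blender}
Let $f$ be a diffeomorphism of a closed 3-manifold with hyperbolic periodic orbits $P,Q$ of unstable dimensions $1$ and $2$. Suppose that $W^u(P)$ meets $W^s(Q)$, that $W^u(Q)$ meets $W^s(P)$, and that $P$ has a transverse homoclinic point. Then every $C^1$-neighborhood of $f$ contains a non-empty open set of diffeomorphisms $g$ such that $W^u(Q_g)\subset\overline{W^u(P_g)}$.
\end{prop}

\begin{proof}
A cycle of coindex one in which one saddle has a non-trivial homoclinic class can be stabilized \cite{BDK}. So arbitrarily near $f$ there is an open set in which $P_g$ and $Q_g$ belong to the same chain class. For generic $g$ in this set, the chain class is the homoclinic class of $P_g$ \cite{BC}.

By \cite[Theorem 6.4]{BD2}, applied to $g^{-1}$, for generic such $g$ there is a transitive hyperbolic set containing both $P_g$ and a blender-horseshoe $\Lambda$ with contracting center. Thus there is a $C^1$-open family $\mathcal D$ of curves, each of which meets $W^u(\Lambda)$, and this persists under perturbation. The family contains the local strong stable manifold of a periodic point $R\in\Lambda$, namely any periodic point other than the two reference saddles.

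By the connecting lemma \cite{Hay} we may perturb so that $W^s(Q_g)$ meets $W^u(R)$, in a direction transverse to the center-unstable plane. Backward iterates of an arc through the intersection accumulate on $W^{ss}_{loc}(R)$ in the $C^1$ topology. Hence $W^s(Q_g)$ contains a curve of $\mathcal D$, which is an open condition. By the inclination lemma, every curve crossing $W^u(Q_g)$ transversely then meets $W^u(\Lambda)\subset\overline{W^u(P_g)}$.
\end{proof}

\section{The local model}\label{s.model}

\subsection{The equations}

Let $K$ be a large constant. For $(q,v)\in T^1C_p$, let $n$ be the rotation of $v$ by $\pi/2$. The \emph{model flow}, with time $\tau$, is
\begin{equation}\label{e.model}
q'=Kv+V_0(q),\qquad \nabla_\tau v=-\langle An,v\rangle\, n .
\end{equation}
Outside the plug it reads
$$x'=x+K\cos t,\qquad y'=-y+K\sin t,\qquad t'=\sin2t .$$
Put $a=\langle Av,v\rangle$, so that $a=\cos 2t$ outside the plug.

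Describe a tangent vector by $\delta q=\alpha v+\beta n$ and $\nabla_\delta v=\omega n$. Differentiating \eqref{e.model} and using \eqref{e.A} gives
\begin{equation}\label{e.lin}
\begin{aligned}
\alpha'&=a\alpha,\\
\beta'&=K\omega-a\beta+O(1)\,\alpha,\\
\omega'&=2a\omega+Kk\beta+O(k)\,\alpha+O(k)\,\beta .
\end{aligned}
\end{equation}
The implied constants do not depend on $K$. The term $Kk\beta$ is the curvature term of the Jacobi equation. The two $O(k)$ terms come from $\nabla A$ and from the curvature evaluated on $V_0$ and $\delta q$. The divergence of the flow is $2a$.

For a constant $s\in[0,1]$ and a solution of $t'=\sin 2t$, we also consider the \emph{flat system}
\begin{equation}\label{e.flat}
\delta x'=\delta x-K\sin t\,\delta t,\qquad \delta y'=-\delta y+sK\cos t\,\delta t,\qquad \delta t'=2a\,\delta t .
\end{equation}
For $s=1$ this is \eqref{e.lin} outside the plug. Given a number $\rho$, let $\xi(\rho)$ be the vector
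$$(\alpha,\beta,\omega)=\Big(0,1,\frac{\rho+a}K\Big),\quad\text{respectively}\quad(\delta x,\delta y,\delta t)=\Big(-\sin t,\ s\cos t,\ \frac{\rho+a}K\Big).$$
The two formulas agree outside the plug when $s=1$. We write $s_2(B)$ for the second singular value of a linear map $B$.

\begin{lemma}\label{l.growth}
For large $K$ there are constants $\rho_{\max}$ and $C$ with the following property. For each of the linear systems \eqref{e.lin} and \eqref{e.flat}, there is a function $\rho:\R\to[1,\rho_{\max}]$ such that $\xi(\rho)\exp\int\rho$ is a solution, and such that the propagator $B$ over any time interval $I$ satisfies
$$C^{-1}\le\|B\|\exp\Big(-\int_I\rho\Big)\le C,\qquad s_2(B)\le Ce^{-|I|/2}\|B\| .$$
\end{lemma}

\begin{proof}
The plane $\alpha=0$ is invariant under \eqref{e.lin}. Eliminating $\omega$ on it gives
$$\beta''=a\beta'+b\beta,\qquad b=2a^2-a'+K^2k+O(Kk).$$
Put $c=\langle An,v\rangle$. By \eqref{e.A}, $a^2+c^2=1+O(k)$ and $a'=-2c^2+O(Kk)$. Therefore $b=2+K^2k+O(Kk)$, and $b\ge1+|a|$ when $K$ is large.

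The quotient $\rho=\beta'/\beta$ solves $\rho'=a\rho-\rho^2+b$. The right side is non-negative at $\rho=\pm1$, and negative at $\rho=\pm\rho_{\max}$ for large $\rho_{\max}$. So $[1,\rho_{\max}]$ is forward invariant and $[-\rho_{\max},-1]$ is backward invariant. By compactness they contain solutions $\rho$ and $\rho^-$, respectively, defined for all times. The bounded function $\log(\rho-\rho^-)$ has derivative $a-\rho-\rho^-$. Hence
\begin{equation}\label{e.gap}
\int_I(\rho-a)\ge|I|-C .
\end{equation}

In the frame formed by $\xi(\rho)$, $\xi(\rho^-)$ and the $\alpha$-direction, the system is triangular, with diagonal rates $\rho,\rho^-,a$. This frame and its inverse are bounded. The first diagonal entry of the propagator exceeds each of the others by a factor at least $C^{-1}e^{|I|}$. Variation of constants now gives both estimates.

For \eqref{e.flat}, use the function $\rho$ found for $s=1$. Multiplying $\delta y$ by $s$ shows that $\xi(\rho)\exp\int\rho$ is a solution for every $s$. The line spanned by $\partial_y$ is invariant, with rate $-1$. It makes a definite angle with $\xi(\rho)$, because $\rho+a\ge2\cos^2t$. So the system is again triangular in a bounded frame. Its trace is $2a$, so the third diagonal entry is comparable to $\exp\int(2a-\rho+1)$. By \eqref{e.gap} the first entry dominates the others as before.
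\end{proof}

\subsection{The asymptotic direction}

On the universal cover of $T^1C_p$, let $\Theta_0(q,v)\in\R$ be the asymptotic direction of the geodesic ray issuing from $(q,v)$. We measure it by the angle of the flat cone, starting from a horizontal prong. If the ray misses the plug, then $\Theta_0\equiv t\pmod\pi$.

The function $\Theta_0$ is smooth, and $d\Theta_0(\alpha,\beta,\omega)=J'(\infty)$, where $J''=kJ$ along the ray, $J(0)=\beta$ and $J'(0)=\omega$. In particular
\begin{equation}\label{e.theta}
d\Theta_0\ge\omega\qquad\text{whenever }\beta\ge0\text{ and }\omega\ge0 .
\end{equation}

\begin{lemma}\label{l.orbit}
For large $K$, the model flow has an orbit which meets the plug and has the following form. For very negative times it satisfies $t=\pi/2$, $|x|\le2$, $y\le-3$, in a chart around a vertical prong. For very positive times it satisfies $t=0$, $x>1$, $|y|\le10$, in a chart around a horizontal prong.
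\end{lemma}

\begin{proof}
Consider the initial conditions $y=-3$, $t=\pi/2$, $|x|\le2$. Their backward orbits have the required form.

The geodesics with $x=\pm2$ miss the plug and pass on opposite sides of it. Their values of $\Theta_0$ are congruent to $\pi/2$ modulo $\pi$ and differ by $(p-2)\pi$. By Clairaut's relation, all the geodesics of the family cross the circle $r=10$ outwards, at an angle at most $\arcsin(1/5)$ with the radial direction.

As $K\to\infty$, the vector field \eqref{e.model} divided by $K$ converges to the geodesic field on compact sets. So for large $K$ the model orbits also cross $r=10$, at an angle less than $\pi/4$, and the exit vector depends continuously on $x$. By the intermediate value theorem, some exit vector has $\Theta_0\in\pi\Z$. Its ray misses the plug, so $t=0$ in a suitable chart, and in this chart $x>1$. From then on $x'=x+K$ and $y'=-y$. The orbit meets the plug, since otherwise $\cos t$ would remain zero.
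\end{proof}

We now fix $K$ large enough for all the prong numbers of $\varphi$.

\section{Volume hyperbolicity}\label{s.vol}

\subsection{The flow}

Near each singular orbit let $s=\chi(\log r/\log\eps)$, where $\chi$ is a fixed cutoff function with values in $[0,1]$. We choose it so that $s=1$ for $r\le\eps^{2/3}$ and $s=0$ for $r\ge\eps^{1/3}$. In centered charts put
$$Z=\partial_x(xs)\,\partial_y-\partial_y(xs)\,\partial_x ,$$
and extend $s$ and $Z$ by zero. The field $Z$ is divergence free. As $\eps\to0$ we have, uniformly,
\begin{equation}\label{e.Z}
Z-s\,\partial_y\to0,\qquad \eps\,DZ\to0 .
\end{equation}
Outside the plugs define a vector field on $E$ by
\begin{equation}\label{e.X}
X_\eps=V+\eps K\cos t\;\partial_x+\eps K\sin t\;Z+\sin2t\;\partial_t .
\end{equation}
This formula is invariant under the transitions of \S\ref{ss.bundle}. Where $r\le\eps^{2/3}$, it is the sum of $\partial_z$ and the model field scaled by $\eps$, and we extend it over the plugs in that way.

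We have $dz(X_\eps)=1$, so the linearized flow preserves $\ker dz$. \emph{On this bundle we measure base directions in units of $\eps$.} The function $a$ and the component $\omega$ are defined on all of $E$, with $a=\cos2t$ and $\omega=\delta t$ outside the plugs. The divergence of $X_\eps$ is $2a$ everywhere.

\subsection{Domination}

\begin{prop}\label{p.dom}
Let $\eps$ be small, and let $Y$ be sufficiently $C^1$-close to $X_\eps$ with $dz(Y)=1$. Then the flow of $Y$ has a dominated splitting $\ker dz=E^{cs}\oplus E^u$, where $E^u$ is a uniformly expanded line field. This line field has an orientation for which positive vectors satisfy:
\begin{enumerate}
\item[(U1)] $|\alpha|<\beta/5$ and $|\omega|<C\beta$, where $r\le\eps^{2/3}$;
\item[(U2)] $\omega>0$, where $a\ge-1/2$;
\item[(U3)] $\sin t\cdot\delta x<0$, outside the plugs where $|\cos t|\le1/2$.
\end{enumerate}
\end{prop}

Outside the plugs, the condition $a\ge-1/2$ means $|\cos t|\ge1/2$.

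\begin{proof}
Fix a large $T$ and consider an orbit segment of $X_\eps$ of length $2T$. If it stays in $\{r\le\eps^{2/3}\}$, it is a segment of the model flow. Otherwise, since $|r'|\le r+C\eps$, the radius changes by a bounded factor along it. For small $\eps$ the segment then avoids the plugs, and $s$ varies by $o(1)$ along it. By \eqref{e.Z}, its linearized equation is $o(1)$-close to a flat system \eqref{e.flat}.

Let $B,B'$ be the time $T$ propagators over two consecutive segments. By Lemma \ref{l.growth}, for small $\eps$ and for $Y$ close to $X_\eps$,
$$\|B\|\ge e^T/C,\qquad s_2(B)\le Ce^{-T/2}\|B\|,\qquad\|B'B\|\ge\|B'\|\,\|B\|/C ,$$
with $C$ independent of $T$.

Let $u$ be a unit vector along the longest axis of the image of the unit ball under $B$. The last two inequalities give $|B'u|\ge\|B'\|/2C$ for large $T$. Consider the continuous cone field $\{\xi:|B\xi|\ge\|B\|\,|\xi|/3C\}$. The image of this cone under $B$ is within an angle $O(e^{-T/2})$ of $u$, so it lies strictly inside the corresponding cone for $B'$. Its vectors are expanded by at least $e^T/3C^2$. The cone criterion gives the splitting.

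Both $E^u$ and the model direction $\xi(\rho)$ are within an angle $O(e^{-T/2})+o(1)$ of $u$. So at every point $E^u$ is as close as we wish to $\xi(\rho)$ for some $\rho\in[1,\rho_{\max}]$. These vectors do not depend on the chart. At each point they form a segment, which varies continuously and stays away from $0$. They therefore orient $E^u$. They satisfy (U1)--(U3) with a uniform margin, which proves the proposition.
\end{proof}

\subsection{Contraction of area}

The flow of $X_\eps$ has orbits along which area in $E^{cs}$ is neutral. We correct this by a small perturbation.

Choose a smooth function on $M$ which is negative outside the plugs and has zero integral on every fiber. Solving the Poisson equation on the fibers, write it as $\dv W$ for a vector field $W$ tangent to the fibers. Lift $W$ to $E$ so that $\omega(W)=0$. We consider vector fields
\begin{equation}\label{e.Y}
Y=X_\eps+\delta W+Y' .
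\end{equation}
Here $\delta>0$, and $Y'$ is tangent to $\ker dz$ and supported in a fixed compact subset of $\{k>0\}$. Both $\delta$ and $\|Y'\|_{C^1}$ will be small in terms of $\eps$ and of this compact set.

\begin{prop}\label{p.area}
For such $Y$, positive vectors of $E^u$ satisfy $\omega\ge0$, and equality can hold only outside the plugs at points where $\cos t=0$. Moreover, area along $E^{cs}$ is uniformly contracted.
\end{prop}

\begin{proof}
Let $\xi(\tau)$ be the orbit of a positive vector of $E^u$. The term $\delta W$ changes the equation for $\omega$ by $O(\delta k)|\xi|$, because $d\omega$ is a multiple of the curvature. The term $Y'$ changes it by $o(1)k|\xi|$. Hence \eqref{e.lin} and (U1) give a constant $c>0$ such that
\begin{equation}\label{e.omega}
\omega'\ge2a\omega+ck|\xi|
\end{equation}
on all of $E$. In particular $\omega\exp(-2\int_0^\tau a)$ is non-decreasing.

Suppose $\omega(0)\le0$. Then $\omega\le0$ for all negative times, so $a<-1/2$ for all negative times by (U2). If $\omega(0)<0$, then $|\omega(\tau)|\ge e^{|\tau|}|\omega(0)|$ for $\tau<0$, which is impossible in $E^u$. So $\omega$ vanishes on the whole past, and by \eqref{e.omega} the past orbit avoids the plugs. It solves $t'=\sin2t$ with $\cos2t<-1/2$ for all negative times. This forces $\cos t=0$.

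For the last assertion it suffices to show that $\int\dv Y\,d\mu<\lambda^u(\mu)$ for every ergodic measure $\mu$, where $\lambda^u$ is the exponent along $E^u$. The set where $\omega>0$ is forward invariant, so its measure is $0$ or $1$. If it is $0$, then $\dv Y=-2+\delta\dv W<0$ almost everywhere. If it is $1$, then \eqref{e.omega} and $\omega\le|\xi|$ give
$$\lambda^u(\mu)\ge\int(2a+ck)\,d\mu .$$
On the other hand,
$$\dv Y-2a-ck=\delta\dv W+\dv Y'-ck$$
is negative at every point. Indeed, $k$ is bounded below on the support of $Y'$ and on the compact set $\{\dv W\ge0\}$.
\end{proof}

\section{A heterodimensional cycle}\label{s.cycle}

There is a regular periodic orbit $\gamma_0$ of $V$ along which the horizontal direction is reversed. To find it, lift $\varphi$ to a pseudo-Anosov map $\hat\varphi$ of the branched double cover that orients the unstable foliation. This cover is connected by hypothesis. Let $\iota$ be its involution. A small regular rectangle is crossed by its image under $\iota\hat\varphi^n$ for large $n$, and so contains a fixed point of this map.

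Fix a small flat tube $U$ around $\gamma_0$, away from the singular orbits. For small $\eps$, the flow of $X_\eps$ over $U$ is
$$x'=x+\eps K\cos t,\qquad y'=-y,\qquad t'=\sin2t .$$
It has two periodic orbits there, each covering $\gamma_0$ twice:
$$P=\{x=y=0,\ \cos t=0\},\qquad Q=\{x=-\eps K\cos t,\ y=0,\ \sin t=0\}.$$
Their exponents are $1,-1,-2$ and $2,1,-1$. For every solution $t(\tau)$ there is exactly one bounded solution $x(\tau)$, and it has size $O(\eps)$. Hence the other orbits that remain over $U$ go from $Q$ to $P$. Along them $W^u(Q)$ and $W^s(P)$ are transverse, because $W^u_{loc}(Q)=\{y=0\}$ and $W^s(P)$ contains the direction $\partial_y$.

Where $r\geq\eps^{1/3}$, the field $X_\eps$ equals $V$ on the attracting sheet $\{\cos t=0\}$. So a homoclinic orbit of $\gamma_0$ gives a transverse homoclinic orbit of $P$.

\begin{lemma}\label{l.conn}
There are arbitrarily small $\eps$ for which $X_\eps$ has an orbit in $W^u(P)\cap W^s(Q)$ that meets a plug.
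\end{lemma}

\begin{proof}
Choose a singular orbit, and work in the cyclic cover of its tube. There $X_\eps$ is invariant under translation in $z$. Scale the orbit of Lemma \ref{l.orbit} by $\eps$, and continue it as an orbit of $X_\eps$.

In the past it keeps $t=\pi/2$, and it solves
$$x'=x(1-\eps K\partial_ys),\qquad y'=-y+\eps K(s+x\partial_xs).$$
So, going backwards, it reaches $\{y=-r_0\}$ with $|x|\le2\eps$. In the future it keeps $t=0$, and it reaches $\{x+\eps K=r_0\}$ with $|y|\le10\eps$. The time $\tau(\eps)$ between these two crossings is continuous in $\eps$ and tends to infinity as $\eps\to0$.

The invariant leaves of $\gamma_0$ are dense. We can therefore choose a point $w^-=(0,-r_0,z^-)$ on the incoming prong whose backward $V$-orbit converges to $\gamma_0$. Likewise, choose $w^+=(r_0,0,z^+)$ on the outgoing prong whose forward $V$-orbit converges to $\gamma_0$. These two half-orbits stay at a positive distance from the singular orbits.

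Let $T_0$ be a period of the singular orbit that fixes all its prongs. There are arbitrarily small $\eps$ with $\tau(\eps)\equiv z^+-z^-\pmod{T_0}$. For such $\eps$, translate our orbit so that its two crossings occur at heights $z^-$ and $z^+$ modulo $T_0$.

At the first crossing the orbit lies in $\{\cos t=0\}$, and it is horizontally $2\eps$-close to $w^-$. Its past is therefore a $V$-orbit converging to $P$. On $\{\sin t=0\}$, the horizontal translation by $\eps K\cos t$ conjugates $X_\eps$ to $V$ outside the plugs. After this translation, the second crossing is vertically $10\eps$-close to $w^+$. So the future of the orbit converges to $Q$.
\end{proof}

Fix such an $\eps$, small enough for the finitely many requirements in this paper. Take a small flow box inside $\{k>0\}$ which the connecting orbit crosses just once. After adding $\delta W$, the continuations of its two half-orbits enter and leave the box at points that tend to the original ones as $\delta\to0$. A vector field $Y'$ supported in the box joins them again, with $\|Y'\|_{C^1}\to0$.

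We thus obtain a smooth field $Y$ as in \eqref{e.Y}. Let $f:N\to N$ be its return map. We keep the names $P,Q$ for the corresponding periodic orbits of $f$. Then $f$ is volume hyperbolic and satisfies the hypotheses of Proposition \ref{p.blender}. Moreover, every $g$ that is $C^1$-close to $f$ has the following properties.
\begin{enumerate}
\item[(a)] $W^u(Q_g)$ and $W^s(P_g)$ have a transverse intersection.
\item[(b)] Every half-orbit of $g$ that stays over a fixed neighborhood of $\gamma_0\cap\Sigma$, whose size is independent of $\eps$, converges to $P_g$ or to $Q_g$.
\item[(c)] For suitable lifts, $d(\Pi\wt g(w),\wt\varphi\,\Pi(w))\le C_0\eps$ for all $w\in\wt N$, with $C_0$ independent of $\eps$.
\end{enumerate}
Property (b) holds because the chain recurrent set of the maximal invariant set over $U$ is the isolated hyperbolic set $P\cup Q$, and this persists under perturbation. Property (c) holds because the projection of an orbit of $Y$ has velocity $V+O(\eps)$.

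Put $D=1+2C_0\lambda/(\lambda-1)$. By (c), for any two points $w,w'$,
\begin{equation}\label{e.thin}
d_y(\Pi\wt g^n(w),\Pi\wt g^n(w'))\le D\eps\quad\text{for large }n,
\end{equation}
uniformly on compact sets.

\section{Absence of closed unstable curves}\label{s.closed}

Fix a narrow cone field around the positive direction of $E^u$ which is strictly invariant under $Df$. A \emph{$u$-curve} is a piecewise $C^1$ curve tangent to this cone field.

\begin{prop}\label{p.closed}
There is no closed $u$-curve in $\wt N$.
\end{prop}

In this section, lengths in $\wt\Sigma$ are measured in units of $\eps$. Put
$$h=2D+6,\qquad R_0=h+2,\qquad L=9h,\qquad R=R_0+L+h .$$
These constants do not depend on $\eps$. So we may assume that (U1) holds within distance $R$ of each singularity, and that distinct singularities are much more than $2R$ apart.

\begin{lemma}\label{l.Theta}
Over the ball of radius $R$ around a singularity of $\wt\Sigma$, there is a function $\Theta$ with $|\Theta-\Theta_0|<\pi/6$ whose derivative along $E^u$ is bounded below by a positive constant.
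\end{lemma}

\begin{proof}
By \eqref{e.theta}, (U1) and Proposition \ref{p.area}, the derivative of $\Theta_0$ along $E^u$ is non-negative. It can vanish only outside the plug at points where $\cos t=0$. Let $\Theta_1$ be a smooth function on $T^1C_p$ that equals $-x\sin t$ outside the plug. At those points its derivative along $E^u$ is $-\sin t\,\delta x$, which is positive by (U3). By compactness, $\Theta_0+\eta\Theta_1$ works for small $\eta>0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.closed}]
Suppose that $c$ is a closed $u$-curve, and replace it by a high iterate. Then its tangent vectors are so close to $E^u$ that they satisfy (U1)--(U3), and that the functions $\Theta$ increase strictly along it. By \eqref{e.thin}, $\Pi(c)$ has $d_y$-diameter at most $D$.

\smallskip\noindent\emph{Step 1: a tree of pieces.}
Let $\mathcal N$ be a closed $d_y$-ball centered on $\Pi(c)$, with radius between $D+2$ and $D+3$. Choose the radius so that its boundary contains no singularity. Every plug met by $c$ has its center in $\mathcal N$. The set $\mathcal N$ is convex, and its vertical segments have length at most $h$.

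Cut $\mathcal N$ along the vertical leaves through its singularities. This leaves flat rectangles, possibly of infinite width, each of height at most $h$ and of width greater than $2R$. A singularity $o\in\mathcal N$ is adjacent to one rectangle for each of its horizontal prongs. Use a chart centered at $o$ in which this rectangle lies in $\{x\ge0\}$.

The part $\{R_0\le x\le R_0+L\}$ of the rectangle is a \emph{lane}. The \emph{star} of $o$ is the union of the parts $\{x\le R_0+L\}$ of the adjacent rectangles. The \emph{middle} of a rectangle is the part at horizontal distance at least $R_0$ from its adjacent singularities. We call stars and middles \emph{pieces}. The pieces cover $\mathcal N$ and overlap exactly in the lanes. Since vertical leaves separate $\wt\Sigma$, they form a tree whose edges are the lanes.

Over a middle piece, $t$ lifts to a real-valued function on $\wt N$. Call $\lfloor t/\pi\rfloor$ the \emph{index}. It is non-decreasing along $c$, by (U2).

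\smallskip\noindent\emph{Step 2: marked points.}
We claim that whenever $c$ traverses a lane from one end to the other, the traversal contains a point where $|\cos t|\le1/2$ and $x$ moves in the direction of the traversal.

Suppose that $x$ increases by $L$ and that there is no such point. By (U3), $t$ stays in $(-\pi/3,4\pi/3)$ modulo $2\pi$. By (U2), the traversal consists of at most three consecutive arcs, on which $\cos t\ge1/2$, $|\cos t|\le1/2$ and $\cos t\le-1/2$. On the second arc $x$ decreases. On each of the others, (U1) shows that $\delta y=\alpha\sin t+\beta\cos t$ has constant sign and that $|\delta x|\le4|\delta y|$. So $x$ increases by at most $8h<L$, a contradiction. The opposite direction is symmetric.

Mark one such point in each traversal. Between two successive marked points, $c$ stays over a single piece. Traversals of a given lane alternate in direction. Hence, by (U3), consecutive marked points \emph{of the same lane} have indices of different parity.

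\smallskip\noindent\emph{Step 3: comparison of marked points.}
On a star let $F=\Theta$, and on a middle piece let $F$ be the index. In both cases $F$ is non-decreasing along $c$. We claim that, of two marked points of one lane, the one with the larger index has the larger value of $F$, for either adjacent piece.

Only stars need an argument. A geodesic ray that starts in a lane with $|\cos t|\le1/2$ misses the plug, since its line is at distance at least $\frac{\sqrt3}2R_0-\frac h2>1$ from the cone point. So on the connected set of such vectors with index $i$, the difference $\Theta_0-t$ is a constant multiple of $\pi$. There $\Theta_0$ is within $\pi/6$ of $\pi/2+\pi j(i)$ for some integer $j(i)$. Since $\Theta_0$ increases along fibers, $j$ is strictly increasing. The claim follows from $|\Theta-\Theta_0|<\pi/6$.

\smallskip\noindent\emph{Step 4: induction.}
Let $w,w'$ be consecutive marked points of one lane. We show that $w'$ has a larger index than $w$, by induction on the total number of marked points between them.

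Let $S$ be the piece that $c$ enters at $w$, and $F$ its function. Between $w$ and $w'$, the curve stays over $S$ except for excursions through other lanes of $S$. Since the pieces form a tree, each excursion begins and ends at consecutive marked points of one lane. By induction and Step 3, it increases $F$. Therefore $F(w')\ge F(w)$. By Step 3 again, the index of $w'$ is at least that of $w$. The two indices have different parity, so the inequality is strict.

Since $c$ is closed, it follows that there are no marked points. So $c$ lies over a single piece. This piece is not a star, because $\Theta$ increases strictly along $c$. Over a middle piece, $t$ can cross a level with $|\cos t|\ge1/2$ only upwards. A closed curve must therefore satisfy $|\cos t|<1/2$ throughout. But then $x$ is strictly monotone by (U3), which is a contradiction.
\end{proof}

\section{Robust transitivity: Proof of Theorem \ref{teoC}}\label{s.rt}

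\subsection{Dense invariant manifolds}

\begin{prop}\label{p.dense}
For every $g$ that is $C^1$-close to $f$, both $W^s(P_g)\cup W^s(Q_g)$ and $W^u(P_g)\cup W^u(Q_g)$ are dense in $N$.
\end{prop}

\begin{proof}
The map $g$ is volume hyperbolic and strictly preserves the cone field of \S\ref{s.closed}. By (c), the limits
$$\pi_x(w)=\lim_{n\to\infty}\wt\varphi^{-n}\Pi\wt g^n(w),\qquad \pi_y(w)=\lim_{n\to\infty}\wt\varphi^{n}\Pi\wt g^{-n}(w)$$
exist in the metric completions of $T_x$ and $T_y$. These maps are continuous and semiconjugate $\wt g$ to $\wt\varphi$. They are within $D\eps$ of $\Pi$ for $d_x$ and $d_y$, respectively.

Suppose that $\pi_x$ is not constant on some path. Then its image contains an arc of $T_x$. Vertical leaves are dense in $\Sigma$, so the path contains a point $w$ for which $\pi_x(w)$ is the vertical leaf through a lift $q$ of a point of $\gamma_0\cap\Sigma$. Then $d_x(\Pi\wt g^nw,\wt\varphi^nq)\le D\eps$ for all $n\geq0$. As in \eqref{e.thin}, the same bound holds for $d_y$ when $n$ is large. By (b), the projection of $w$ lies in $W^s(P_g)\cup W^s(Q_g)$. The symmetric statement holds for $\pi_y$ and unstable manifolds. So it suffices to prove that neither $\pi_x$ nor $\pi_y$ is constant on an open set.

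We first note a consequence of the fibered structure. Let $S\subset\wt N$ be a compact set such that $\Pi\wt g^n(S)$ has bounded diameter for $n\geq0$. Then $\wt g^n(S)$ is covered by $O(n)$ balls of any fixed radius. Indeed, let $\zeta$ be the deck translation along the fiber, which commutes with $\wt g$. For $w,w'\in S$, the point $\wt g^nw'$ is at bounded distance from $\zeta^{m_n}\wt g^nw$ for some integer $m_n$. Since $\wt g$ is Lipschitz, $m_{n+1}-m_n$ is bounded. The same applies to backward iterates.

Suppose that $\pi_x$ is constant on an unstable arc. The projections of its forward iterates have bounded diameter for both $d_x$ and $d_y$. So these iterates have exponentially large length and are covered by $O(n)$ small balls. Some iterate therefore contains two points that are arbitrarily close in $\wt N$, but at distance at least $1$ along the arc. A small perturbation of the subarc between them is a closed $u$-curve. This contradicts Proposition \ref{p.closed}.

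Suppose now that $\pi_y$ is constant on a very small disc $\Delta$, tangent to $E^{cs}$ at its center. The projections of its backward iterates have bounded diameter. The discs $\wt g^{-n}(\Delta)$ are nearly tangent to $E^{cs}$, so their area grows exponentially. They are covered by $O(n)$ small coordinate boxes, each having a coordinate direction inside the unstable cone. For large $n$, the projection along this direction cannot be injective on the part of $\wt g^{-n}(\Delta)$ in every box. Hence two distinct points of $\wt g^{-n}(\Delta)$ are joined by a $u$-curve.

The image of this curve under $\wt g^n$ has both ends on $\Delta$, and is tangent to a strictly smaller cone field. By transversality, its length is bounded below independently of the size of $\Delta$. If $\Delta$ is small enough, the curve can be perturbed to a closed $u$-curve. This is again a contradiction.
\end{proof}

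\subsection{The two cross sections}

\begin{proof}[Proof of Theorem \ref{teoC}]
By Proposition \ref{p.blender}, arbitrarily near $f$ there is a non-empty open set $\mathcal V$ of diffeomorphisms $g$ with $W^u(Q_g)\subset\overline{W^u(P_g)}$. By (a) and the inclination lemma, we also have $W^s(Q_g)\subset\overline{W^s(P_g)}$. Proposition \ref{p.dense} then shows that both $W^s(P_g)$ and $W^u(P_g)$ are dense. By the inclination lemma again, every $g\in\mathcal V$ is transitive. Choosing a smooth $g\in\mathcal V$ proves (i).

Now suppose that $m\,e(E)=0$. The quotient of $E$ by the group $\Z/m$ of fiber rotations is then a trivial bundle. A trivialization gives a smooth map $\theta:E\to\R/\Z$ which is an equivariant covering of degree $m$ on each circle. For a large integer $j$, the function $\theta+jz/\ell$ has positive derivative along $Y$. Its zero set is a global cross section, and it is a principal $\Z/m$-cover of $M$. Let $M'$ be one of its components. Since $E$ is connected, $M'$ is itself a global cross section. It covers $M$ with degree dividing $m$.

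Take a smooth $g\in\mathcal V$ very close to $f$. Insert a short isotopy from the identity to $gf^{-1}$ in a flow collar of $N$. This gives a smooth flow whose return map to $N$ is $g$, and which still has $M'$ as a cross section. Let $G$ be its return map to $M'$. It is volume hyperbolic, because $g$ is.

In the same way, any diffeomorphism $G'$ that is $C^1$-close to $G$ is the return map of a flow obtained by a $C^1$-small modification in a collar of $M'$. The return map of this flow to $N$ is locally a bounded composition of holonomy maps, each $C^1$-close to the original one. So it lies in $\mathcal V$. The flow therefore has a dense forward orbit, and $G'$ is transitive. This proves (ii).
\end{proof}

\section{Hyperbolic manifolds and circle bundles: Proof of Theorems \ref{teoA} and \ref{teoB}}\label{s.final}

\subsection{Circle bundles}

\begin{proof}[Proof of Theorem \ref{teoB}]
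Suppose that $\Sigma$ is oriented, and write $\sigma_o=\pm1$ for the sign at a singularity $o$ with $p_o$ prongs. Outside the plugs, the equation $2t=0$ defines a section of $E^{\otimes2}$. Near $o$ this section is the horizontal line field, so its index is $\sigma_o(2-p_o)$. The Euler number of $N$ is therefore
\begin{equation}\label{e.euler}
\frac12\sum_o\sigma_o(2-p_o).
\end{equation}
In every genus $g\ge2$ there is a pseudo-Anosov map with $4g-4$ singularities, each with three prongs \cite{MS}. Its foliations are not orientable. Replace it by a power that fixes every singularity, so that the signs can be chosen independently. Then \eqref{e.euler} takes every integer value from $2-2g$ to $2g-2$. Theorem \ref{teoC}(i) concludes the proof.
\end{proof}

\subsection{Hyperbolic manifolds}

Our obstruction to Anosov flows is elementary.

\begin{lemma}\label{l.obstruction}
A closed 3-manifold that contains a closed two-sided surface $S$ of odd Euler characteristic has no Anosov flow.
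\end{lemma}

\begin{proof}
An Anosov flow splits the tangent bundle into a trivial line and two line bundles. Let $a_1,a_2\in H^1(S;\Z/2)$ be the Stiefel--Whitney classes of the latter. Since $S$ is two-sided, $w_1(S)=a_1+a_2$ and $w_2(S)=a_1a_2$. Wu's formula gives $a_1^2=a_1w_1(S)$, so $a_1a_2=0$. Hence $\chi(S)$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teoA}]
Let $\Sigma$ be the connected sum of five projective planes, so that $\chi(\Sigma)=-3$. Liechti and Strenner \cite[Theorem 1.1]{LS} give a pseudo-Anosov map $\psi$ of $\Sigma$ with one orientable invariant foliation and three singularities, each with four prongs. Its dilatation $\lambda_\psi$ has minimal polynomial
$$X^4-X^3-X^2+X-1 .$$
Replacing $\psi$ by its inverse if necessary, assume that the stable foliation is the orientable one. The unstable foliation is then non-orientable, since $\Sigma$ is.

The orientable foliation defines an eigenvector of $\psi^*$ in $H^1(\Sigma;\R)$, with eigenvalue $\pm\lambda_\psi^{\pm1}$. The group $H^1(\Sigma;\Z)$ has rank four, so the characteristic polynomial of $\psi^*$ is the minimal polynomial of this eigenvalue. The displayed polynomial takes the value $-1$ at $X=1$. It follows that $\det(\psi^*-I)$ is odd.

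Let $\varphi=\psi^{2^j}$ with $j\ge2$. Modulo $2$ we have $\varphi^*-I=(\psi^*-I)^{2^j}$, so $\det(\varphi^*-I)$ is odd. Each singularity has period at most $3$ under $\psi$. Its return map under $\varphi$ is therefore an even power of its return map under $\psi$, and preserves local orientations. So a signing exists, and we choose any one.

We claim that $e(E)$ restricts to zero in $H^2(\Sigma;\Z)=\Z/2$. Outside the plugs, $E|_\Sigma$ is the circle bundle of $\mathcal L\otimes\mathbb C$, where $\mathcal L$ is the horizontal line bundle. As the vertical line bundle is trivial, $\mathcal L$ is isomorphic to $\det T\Sigma$, and so extends over $\Sigma$. At a singularity $o$, the resulting extension of $\mathcal L\otimes\mathbb C$ differs from $E$ by the index $\pm(1-p_o/2)$ of the horizontal vector field. Modulo $2$, we obtain
$$e(E)[\Sigma]=w_1(\Sigma)^2[\Sigma]+\sum_o(1-p_o/2)=\chi(\Sigma)+\chi(\Sigma)=0 .$$

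By the Wang sequence, the kernel of $H^2(M_\varphi;\Z)\to H^2(\Sigma;\Z)$ is the cokernel of $\varphi^*-I$ on $H^1(\Sigma;\Z)$. This group has odd order, so $e(E)$ has odd order. Theorem \ref{teoC}(ii) gives a cover $M_j$ of $M_\varphi$, of odd degree, with a robustly transitive diffeomorphism.

The manifold $M_j$ is hyperbolic by Thurston's theorem \cite{Th}. The preimage of $\Sigma$ in it is a two-sided surface of odd Euler characteristic. By Lemma \ref{l.obstruction}, $M_j$ has no Anosov flow. By \cite[Theorem A]{FP1}, it has no partially hyperbolic diffeomorphism. Finally, the volume of $M_j$ is at least $2^j$ times that of $M_\psi$. By Mostow rigidity, the manifolds $M_j$ fall into infinitely many homeomorphism classes.
\end{proof}

\begin{remark}\label{r.orient}
When $\Sigma$ and $M_\varphi$ are oriented, the section used for \eqref{e.euler} shows that $2e(E)$ is Poincar\'e dual to $\sum_\gamma\sigma_\gamma(2-p_\gamma)[\gamma]$, where $\gamma$ runs over the singular orbits. So Theorem \ref{teoC}(ii) applies whenever the unstable foliation is non-orientable and this class vanishes rationally. If $b_1(M_\varphi)=1$, the latter condition just says that the signs can be chosen, constant along orbits, with $\sum_o\sigma_o(2-p_o)=0$.
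\end{remark}

\end{document}
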